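\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\matH}{\mathbb{H}}
\newcommand{\matR}{\mathbb{R}}
\newcommand{\matQ}{\mathbb{Q}}
\newcommand{\matZ}{\mathbb{Z}}

\title{Some spineless hyperbolic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find closed hyperbolic $4$-manifolds containing a quasiconvex surface that does not embed in any covering space, even after a homotopy and even allowing locally knotted points.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{spine} of a manifold $X$ is a closed manifold, embedded piecewise linearly (PL) in the interior of $X$, whose inclusion is a homotopy equivalence. It is not required to be locally flat. We say that a closed surface subgroup $\pi<\pi_1(M)$ is \emph{virtually embedded} if some finite-index subgroup of $\pi$ is the fundamental group of a $\pi_1$-injective closed PL surface embedded in some covering space of $M$.

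Let $M$ be a closed hyperbolic $n$-manifold. If $n\ge5$, every surface subgroup is virtually embedded by general position. The same is true for $n=3$ by the compact core theorem \cite{S1}, and the cover can be chosen finite by subgroup separability \cite{S2,A}. In this paper we show that dimension four is an exception.

Hyperbolic $4$-manifolds homotopy equivalent to a closed surface were studied by Gromov, Lawson and Thurston \cite{GLT}, Kuiper \cite{Ku} and Kapovich \cite{Ka}, who found non-trivial plane bundles among them. Reflecting in a knotted necklace of spheres gives examples that are not plane bundles \cite{GLT}. These still have a spine, assembled from cones on the knot. Outside hyperbolic geometry, the first spineless $4$-manifold was found by Matsumoto \cite{Ma}, and is homotopy equivalent to the torus. We refer to \cite{CS} for higher dimensions, and to \cite{LL,HP} for $4$-manifolds homotopy equivalent to the sphere. We are not aware of any hyperbolic example in the literature.

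Let $W<\mathrm{Isom}(\matH^4)$ be the reflection group of a compact right-angled polytope, for instance the $120$-cell. We prove:

\begin{thm}\label{thm:spineless}
The group $W$ contains a convex cocompact subgroup $\Gamma_0$, isomorphic to the fundamental group of a closed orientable surface, such that $\matH^4/\pi$ has no spine for any finite-index subgroup $\pi<\Gamma_0$.
\end{thm}

\begin{thm}\label{thm:closed}
If the fundamental group of a closed hyperbolic $4$-manifold is commensurable with $W$, then it contains a quasiconvex surface subgroup that is not virtually embedded.
\end{thm}

Quasiconvex subgroups of $W$ are separable \cite{H}, so the failure has nothing to do with separability.

The idea is to place the necklaces in $S^1\times S^2$ rather than in $S^3$. We view $S^1\times S^2$ as the boundary at infinity of $\matH^4/\langle g\rangle$, for an element $g\in W$, and choose two necklaces of walls of $W$ such that:
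\begin{itemize}
\item[(a)] each of them represents a generator of $H_1(S^1\times S^2)$;
\item[(b)] the Alexander polynomial of their exterior has an irreducible symmetric factor of multiplicity one that involves the $S^1$ direction.
\end{itemize}
By (a), the element $g$ and the reflections in the necklaces generate a virtual surface group. A spine would have only isolated knotted points, and these contribute polynomials in the meridian alone. A Fox--Milnor condition \cite{FM} then contradicts (b). The use of a knot with winding number one in a solid torus to prevent a spine is due to Matsumoto \cite{Ma}. Our contribution is to realize it inside a hyperbolic lattice, in a way that survives in every finite cover.

The method has two limits. It needs right-angled walls, and it says nothing about wild embeddings. We therefore leave the following questions open.

\begin{quest}
Does Theorem \ref{thm:closed} hold for every closed hyperbolic $4$-manifold?
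\end{quest}

\begin{quest}
Let $X$ be a complete hyperbolic $4$-manifold homotopy equivalent to a closed surface $\Sigma$. Is some homotopy equivalence $\Sigma\to X$ a topological embedding?
\end{quest}

Section \ref{sec:torsion} contains the obstruction to the existence of a spine. The necklaces are built in Section \ref{sec:necklaces}. In Section \ref{sec:manifolds} we reflect in them and compute the obstruction.

\section{Spineless manifolds from Reidemeister torsion}\label{sec:torsion}

In this section we give a condition on the boundary of a $4$-manifold that has a spine.

Let $H$ be a finitely generated free abelian group, written multiplicatively. Let $\matQ(H)$ be the field of fractions of $\matZ[H]$, with the involution $q\mapsto\bar q$ that inverts the elements of $H$. Consider a finite complex $Z$ with a homomorphism $H_1(Z)\to H$. If $H_*(Z;\matQ(H))=0$, we call $Z$ \emph{acyclic}, and its Reidemeister torsion $\tau(Z)\in\matQ(H)^*$ is defined up to multiplication by $\pm H$. The same applies to pairs. We write $\doteq$ for equality up to $\pm H$.

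We use the following standard facts \cite{Mi,T}.
\begin{itemize}
\item[(T1)] Torsion is multiplicative in exact sequences. In particular, if a $3$-manifold is cut into acyclic pieces along tori whose first homology maps non-trivially to $H$, then it is acyclic and its torsion is the product of those of the pieces.
\item[(T2)] Let $\mu\in H$ be non-trivial. If $S$ is a compact surface and the circle factor is sent to $\mu$, then $\tau(S\times S^1)\doteq(\mu-1)^{-\chi(S)}$. The exterior of a knot $K\subset S^3$ with meridian $\mu$ has torsion $\Delta_K(\mu)/(\mu-1)$. The exterior of a two-component link, with $H$ its first homology, has torsion the Alexander polynomial, provided that this is non-zero.
\item[(T3)] If $Z$ is a compact oriented $4$-dimensional cobordism between $Y$ and $Y'$ and the pair $(Z,Y')$ is acyclic, then so is $(Z,Y)$, and $\tau(Z,Y)\doteq\overline{\tau(Z,Y')}^{\,-1}$.
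\end{itemize}

Now let $X$ be a compact oriented PL $4$-manifold homotopy equivalent to a closed orientable surface $\Sigma$. Assume that its intersection form is zero, and set $Y=\partial X$. By duality $H_1(X,Y)=0$ and $H_2(X,Y)\cong\matZ$. Hence $Y$ is connected and there is an exact sequence
\begin{equation}\label{eq:sequence}
0\longrightarrow\matZ\longrightarrow H_1(Y)\longrightarrow H_1(\Sigma)\longrightarrow0 .
\end{equation}
We set $H=H_1(Y)$, which is free abelian, and call $\mu$ a generator of the kernel. After choosing a splitting $H=\langle\mu\rangle\times H'$, we get the Laurent polynomial ring
$$\Lambda=\matQ(\mu)[H'].$$
It is a unique factorization domain with field of fractions $\matQ(H)$, and the involution preserves it. An irreducible $f\in\Lambda$ is \emph{symmetric} if $\bar f$ is a unit multiple of $f$.

\begin{prop}\label{prop:criterion}
If $X$ has a spine, then $Y$ is acyclic, and every symmetric irreducible $f\in\Lambda$ has even multiplicity in $\tau(Y)$.
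\end{prop}

\begin{proof}
Identify $\Sigma$ with the spine. Let $\nu$ be a regular neighbourhood of $\Sigma$, and set $Y'=\partial\nu$ and $Z=X\setminus\mathrm{int}\,\nu$. By excision $H_*(Z,Y')\cong H_*(X,\nu)=0$, and by duality $H_*(Z,Y)=0$. This identifies $H_1(Z)$ and $H_1(Y')$ with $H$, compatibly with the maps to $H_1(\Sigma)$.

A PL surface in a $4$-manifold is locally flat away from the vertices of a triangulation, and near a vertex it is the cone on a knot. So $Y'$ is obtained from $\Sigma_0\times S^1$, where $\Sigma_0$ is $\Sigma$ minus some discs, by attaching one knot exterior to each boundary torus, with the meridian matched to the circle factor. The circle factor generates the kernel of $H_1(Y')\to H_1(\Sigma)$, so it is $\mu^{\pm1}$. By (T1) and (T2), the manifold $Y'$ is acyclic and $\tau(Y')$ is a unit of $\Lambda$.

The chain complex of $(Z,Y')$ over $\matZ[H]$ becomes exact under the augmentation $\matZ[H]\to\matZ$. The rank of a matrix cannot increase under specialization, so the complex is also exact over $\matQ(H)$. Set $q=\tau(Z,Y')$. By (T1) and (T3), both $Z$ and $Y$ are acyclic and
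$$\tau(Y)\,\bar q^{\,-1}\doteq\tau(Z)\doteq\tau(Y')\,q .$$
Thus $\tau(Y)$ is a unit of $\Lambda$ times $q\bar q$. A symmetric $f$ has the same multiplicity in $q$ and in $\bar q$.
\end{proof}

\section{The necklaces}\label{sec:necklaces}

In Section \ref{sec:link} we choose a link in $S^1\times S^2$ and study its polynomial. In Section \ref{sec:walls} we follow the link with walls of $W$.

\subsection{The link}\label{sec:link}
Consider the two-bridge link $\mathfrak b(14,5)\subset S^3$; see \cite[Chapter 12]{BZ}. Both components are unknotted. Its group is $\langle a,b\mid aw=wa\rangle$, where $a$ and $b$ are meridians and
$$w=b\,a\,b^{-1}a^{-1}b^{-1}a\,b\,a\,b^{-1}a^{-1}b^{-1}a\,b .$$
The $i$-th exponent here is $(-1)^{\lfloor 5i/14\rfloor}$. The exponent sum of $b$ in $w$ is $-1$, so the linking number is $\pm1$. The Alexander polynomial is the abelianized Fox derivative
$$\frac{\partial w}{\partial b}=1-a-b^{-1}+ab^{-1}-a^2b^{-1}-ab^{-2}+a^2b^{-2}.$$
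Writing $t=a$ and $\mu=b^{-1}$, this becomes
$$D(t,\mu)=\mu(\mu-1)\,t^2-(\mu^2-\mu+1)\,t+(1-\mu).$$

The exterior of the component with meridian $a$ is a solid torus, in which the other component $L_1$ has winding number one. Complete it to $S^1\times S^2$ by adding a second solid torus, with core $L_2$. The link $L_1\cup L_2\subset S^1\times S^2$ satisfies (a), and its exterior is that of $\mathfrak b(14,5)$. The class $t$ maps to a generator of $H_1(S^1\times S^2)$, and the meridians of $L_1$ and $L_2$ are both homologous to $\mu^{\pm1}$.

To deal with covers, for $m\ge1$ we define a polynomial $D_m$ by
$$D_m(t^m,\mu)=\prod_{\zeta^m=1}D(\zeta t,\mu).$$

\begin{lemma}\label{lem:polynomial}
For every $m\geq1$, the polynomial $D_m(s,\mu)$ is an irreducible quadratic in $s$ over $\matQ(\mu)$. Moreover $D_m(s^{-1},\mu^{-1})\doteq D_m(s,\mu)$.
\end{lemma}

\begin{proof}
The discriminant of $D$ is $\mu^4+2\mu^3-5\mu^2+2\mu+1$. It takes the value $-7$ at $\mu=-1$, so it is not a square in $\matQ(\mu)$. Hence the roots $\alpha,\beta$ of $D$ are conjugate in a quadratic extension of $\matQ(\mu)$.

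The roots of $D_m$ are $\alpha^m$ and $\beta^m$. If they were in $\matQ(\mu)$ they would be equal, and $\alpha/\beta$ would be a root of unity. This is impossible, because
$$\frac\alpha\beta+2+\frac\beta\alpha=\frac{(\alpha+\beta)^2}{\alpha\beta}=-\frac{(\mu^2-\mu+1)^2}{\mu(\mu-1)^2}$$
is not constant. The last assertion follows from the identity $t^2\mu^2D(t^{-1},\mu^{-1})=D(t,\mu)$.
\end{proof}

\subsection{The walls}\label{sec:walls}
A \emph{wall} is the fixed hyperplane of a reflection in $W$. Two distinct walls are either orthogonal or at positive distance. A \emph{wall ball} is a closed round ball in $S^3=\partial\matH^4$ whose boundary is the sphere at infinity of a wall. Thus the boundaries of two wall balls are equal, orthogonal or disjoint.

The walls are locally finite and cut $\matH^4$ into compact polytopes, so every geodesic ray crosses infinitely many of them. It follows that every point of $S^3$ lies in the interior of arbitrarily small wall balls.

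Let $g\in W$ be the product of the reflections in two disjoint walls. We choose coordinates $S^3=\matR^3\cup\{\infty\}$ in which $g(x)=\lambda x$ with $\lambda>1$. Set $\Omega_0=\matR^3\setminus\{0\}$, so that $\Omega_0/\langle g\rangle=S^1\times S^2$.

\begin{defn}
A \emph{necklace} of period $p\ge2$ is a sequence $(B_j)_{j\in\matZ}$ of wall balls in $\Omega_0$ such that $gB_j=B_{j+p}$, the spheres $\partial B_j$ and $\partial B_{j+1}$ are orthogonal, and $B_j\cap B_k=\emptyset$ when $|j-k|\ge2$.
\end{defn}

The union of the balls of a necklace projects to a tame solid torus in $S^1\times S^2$. The circles $\partial B_j\cap\partial B_{j+1}$ project to meridians, and the core is called the \emph{core} of the necklace.

\begin{lemma}\label{lem:necklace}
Let $V$ be a tubular neighbourhood of a smooth knot $L\subset S^1\times S^2$ that generates $H_1(S^1\times S^2)$. Then there is a necklace projecting into the interior of $V$, whose core is isotopic in $V$ to $L$ with a local knot tied in it.
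\end{lemma}

\begin{proof}
The preimage $\widetilde V\subset\Omega_0$ of $V$ is a copy of $D^2\times\matR$. Lift a meridian disc of $V$ to a disc $F\subset\widetilde V$. We may assume that $F$ is planar near some interior point $z$. Let $U$ be the open cylinder of $\widetilde V$ between $F$ and $gF$. Choose a wall ball $B_0$ containing $z$ in its interior, so small that it lies in $\mathrm{int}\,\widetilde V$, meets $F$ in a planar disc, and misses $g^kF$ and $g^kB_0$ for all $k\ne0$.

Call $B_0,B_1,\dots,B_p=gB_0$ a \emph{chain} if $B_1,\dots,B_{p-1}$ are wall balls in $U$ and consecutive spheres are orthogonal. We first show that a chain exists. Take a path in $U$ from $\partial B_0$ to $\partial(gB_0)$ and cover it by the interiors of finitely many wall balls in $U$, none of which is contained in another. Any two of these balls with overlapping interiors have orthogonal boundaries. A ball that contains the initial point in its interior is not contained in $B_0$. It does not contain $B_0$ either, since it misses $F$. So its boundary is orthogonal to $\partial B_0$. The same holds at the other end, and we can extract a chain.

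Now take a chain with $p$ minimal; note that $p\ge2$. If $0\le j,k\le p$ and $|j-k|\ge2$, then $\partial B_j$ and $\partial B_k$ are disjoint by minimality. We claim that $B_j\not\subset B_k$. Suppose otherwise. If $j<k$, then the connected set $\partial B_0\cup\dots\cup\partial B_j$ misses $\partial B_k$, so $B_0\subset B_k$. But $B_0$ meets $F$, while $B_k$ does not. If $j>k$, we argue in the same way with $B_p$ and $gF$. Hence $B_j\cap B_k=\emptyset$.

The $\langle g\rangle$-translates of the chain therefore form a necklace. It meets $F$ only in the disc $B_0\cap F$, which is a meridian disc of the necklace. So the core can be taken to cross a meridian disc of $V$ exactly once, and it is then the connected sum of $L$ with a knot in $S^3$.
\end{proof}

We apply the lemma to disjoint neighbourhoods of $L_1$ and $L_2$. We get two disjoint necklaces $(B_{1,j})$ and $(B_{2,j})$, of periods $p_1$ and $p_2$. Let $E\subset S^1\times S^2$ be the complement of the interiors of the two solid tori. Then $H_1(E)=\langle t,\mu\rangle\cong\matZ^2$ as before. Tying a local knot multiplies the torsion by the Alexander polynomial of that knot, evaluated at the meridian. Hence
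\begin{equation}\label{eq:E}
\tau(E)\doteq A(\mu)\,D(t,\mu)
\end{equation}
for some non-zero Laurent polynomial $A$.

\section{The manifolds}\label{sec:manifolds}

We define the surface group in Section \ref{sec:group}, describe the boundary of its quotient in Section \ref{sec:boundary}, and conclude in Section \ref{sec:conclusion}.

\subsection{Defining the manifolds}\label{sec:group}
Each ball $B_{i,j}$ is the ideal boundary of a half-space of $\matH^4$. Removing the interiors of all these half-spaces leaves a right-angled polyhedron $P$, with infinitely many facets, which is invariant under $g$. Let $r_{i,j}\in W$ be the reflection in $\partial B_{i,j}$, and let $R$ be the group generated by all the $r_{i,j}$. By Poincar\'e's theorem \cite{V}, the polyhedron $P$ is a fundamental domain for $R$, and $R$ is the Coxeter group with relations
$$r_{i,j}^2=(r_{i,j}\,r_{i,j+1})^2=1 .$$
Since $gP=P$, the subgroup of $W$ generated by $R$ and $g$ is
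$$\Gamma=R\rtimes\langle g\rangle,\qquad g\,r_{i,j}\,g^{-1}=r_{i,j+p_i}.$$

This is a presentation of the fundamental group of a hyperbolic $2$-orbifold $O$: an annulus whose two boundary circles are mirrors, with $p_1$ and $p_2$ right-angled corners. The core circle of the annulus represents $g$. It cuts $O$ into two suborbifolds $O_1$ and $O_2$, with groups $\Gamma_i=\langle g,r_{i,j}\ (j\in\matZ)\rangle$, and $\Gamma=\Gamma_1*_{\langle g\rangle}\Gamma_2$.

\begin{lemma}\label{lem:cocompact}
The group $\Gamma$ is convex cocompact. It acts properly and cocompactly on $\matH^4\cup\Omega$, for an open set $\Omega\subset S^3$ such that the orbifold $\Omega/\Gamma$ is $E$ with mirrored boundary.
\end{lemma}

\begin{proof}
Let $\overline P$ be the closure of $P$ in $\matH^4\cup\Omega_0$. Its quotient by $\langle g\rangle$ is compact, and its part at infinity projects onto $E$. A point of $\overline P$ lies on at most two facets, which are orthogonal, so finitely many $R$-translates of $\overline P$ fill a neighbourhood of it. Therefore $R\cdot\overline P$ is an open set of the form $\matH^4\cup\Omega$, on which $\Gamma$ acts properly and cocompactly. The set $\Omega$ misses the limit set. So the convex hull of the limit set is closed in $\matH^4\cup\Omega$, and its quotient is compact.
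\end{proof}

Let $\Gamma_0$ be the kernel of the homomorphism $\Gamma\to(\matZ/2)^{p_1+p_2}$ that kills $g$ and sends the $p_1+p_2$ orbits of reflections $r_{i,j}$ under $\langle g\rangle$ to the elements of a basis. Since $p_i\geq2$, this homomorphism is injective on the local groups of $O$. Both orientation characters, on $\matH^4$ and on the universal cover of $O$, factor through it. Hence $\Gamma_0$ is the group of a closed orientable surface, and it preserves the orientation of $\matH^4$.

From now on, we fix a finite-index normal subgroup $\pi\triangleleft\Gamma$ contained in $\Gamma_0$. Let $\Sigma\to O$ be the corresponding cover, and set
$$X=(\matH^4\cup\Omega)/\pi,\qquad Y=\partial X=\Omega/\pi .$$
Then $X$ is a compact oriented smooth $4$-manifold, homotopy equivalent to $\Sigma$, with interior $\matH^4/\pi$. A reflection of $\Gamma$ induces an orientation-reversing diffeomorphism of $X$. Since $H_2(X)\cong\matZ$, the intersection form vanishes. So we are in the setting of Section \ref{sec:torsion}.

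\subsection{The curves and the boundary}\label{sec:boundary}
The core circle of $O$ lifts to disjoint simple closed curves $\gamma_e\subset\Sigma$, indexed by $e\in\pi\backslash\Gamma/\langle g\rangle$. Each covers the core with the same degree $m$, where $\pi\cap\langle g\rangle=\langle g^m\rangle$. These curves cut $\Sigma$ into compact surfaces $S_v$, each of which covers $O_1$ or $O_2$.

\begin{lemma}\label{lem:curves}
The classes $[\gamma_e]\in H_1(\Sigma)$ are primitive and pairwise linearly independent.
\end{lemma}

\begin{proof}
Consider the dual graph, with a vertex for each $S_v$ and an edge for each $\gamma_e$. It is connected and bipartite, and $\Gamma$ acts transitively on its edges. A vertex over $O_i$ has degree
$$[\Gamma_i:(\pi\cap\Gamma_i)\langle g\rangle]\ \ge\ [\Gamma_i:\Gamma_0\cap\Gamma_i]=2^{p_i}\ \ge\ 4 .$$

We show, by a standard argument, that every edge cut has at least $4$ edges. For a set $J$ of vertices, let $c(J)$ be the number of edges with exactly one endpoint in $J$. Among the non-empty proper sets minimizing $c$, choose $J$ of least cardinality. It contains at most half of the vertices. If a translate $J'$ meets $J$, then $J\cup J'$ is proper, and the inequality
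$$c(J\cap J')+c(J\cup J')\le c(J)+c(J')$$
forces $J'=J$. Now no edge has both endpoints in $J$. Indeed, we could translate such an edge to an edge leaving $J$, and get a translate of $J$ that meets $J$ without being equal to it. Hence $c(J)\ge4$.

In particular, for $e\ne e'$ the union $\gamma_e\cup\gamma_{e'}$ does not separate $\Sigma$. So there is a closed curve that crosses $\gamma_e$ once and misses $\gamma_{e'}$. The lemma follows.
\end{proof}

The corner circles of the orbifold $\Omega/\Gamma$ are meridians of the necklaces. Hence a collar of the $i$-th mirrored torus is isomorphic to $O_i\times S^1$, where the circle factor is a meridian. What remains after removing the two collars is a copy of $E$.

The natural map $\pi_1^{\mathrm{orb}}(\Omega/\Gamma)\to\Gamma$ kills the meridians, sends $\pi_1(E)$ onto $\langle g\rangle$, and sends $\pi_1^{\mathrm{orb}}(O_i)$ isomorphically onto $\Gamma_i$. Lifting the decomposition, we see that $Y$ is cut along tori into:
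\begin{itemize}
\item one piece $S_v\times S^1$ for each $v$;
\item one piece $E_e$ for each $e$, which is a copy of the preimage of $E$ in the $m$-fold cover of $S^1\times S^2$.
\end{itemize}
Each $E_e$ is again the exterior of two knots that generate the homology of $S^1\times S^2$. So its two meridians are homologous up to sign, and $H_1(E_e)$ maps isomorphically onto $\langle t^m,\mu\rangle\subset H_1(E)$.

\begin{lemma}\label{lem:meridian}
All the lifted meridians represent the same class in $H=H_1(Y)$ up to sign. This class generates the kernel in \eqref{eq:sequence}.
\end{lemma}

\begin{proof}
The first assertion holds in each piece, and $Y$ is connected. For the second, note that killing the two meridians in $\pi_1(E)$ gives $\pi_1(S^1\times S^2)=\langle g\rangle$. By van Kampen's theorem, killing them in $\pi_1^{\mathrm{orb}}(\Omega/\Gamma)$ gives $\Gamma_1*_{\langle g\rangle}\Gamma_2=\Gamma$. Thus the kernel of $\pi_1(Y)\to\pi$ is normally generated by the lifted meridians.
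\end{proof}

Our two uses of the letter $\mu$ therefore agree up to inversion. The map $H_1(E_e)\to H$ sends $\mu$ to $\mu^{\varepsilon_e}$ with $\varepsilon_e=\pm1$. It sends $t^m$ to an element $s_e$ that projects to $\pm[\gamma_e]\in H_1(\Sigma)$. By Lemma \ref{lem:curves}, the pair $s_e,\mu$ is part of a basis of $H$.

\subsection{The manifold $X$ has no spine}\label{sec:conclusion}
We can now compute the torsion of $Y$. Set
$$f_e=D_m(s_e,\mu^{\varepsilon_e})\in\Lambda .$$

\begin{prop}\label{prop:torsion}
The elements $f_e$ are irreducible and symmetric, and no two of them differ by a unit. The torsion $\tau(Y)$ is a unit of $\Lambda$ times $\prod_ef_e$.
\end{prop}

\begin{proof}
Since $s_e,\mu$ is part of a basis of $H$, Lemma \ref{lem:polynomial} shows that $f_e$ is irreducible and symmetric in $\Lambda$. Its Newton polytope in $H'\otimes\matR\cong H_1(\Sigma;\matR)$ is a non-degenerate segment parallel to $[\gamma_e]$. A unit only translates the Newton polytope, and the directions $[\gamma_e]$ are distinct by Lemma \ref{lem:curves}. This proves the first sentence.

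The universal abelian covers of $E$ and $E_e$ coincide. So the chain complex of $E_e$ over $\matQ(t^m,\mu)$ is obtained from that of $E$ over $\matQ(t,\mu)$ by restriction of scalars. Restricting scalars replaces a determinant by its norm, so \eqref{eq:E} gives
$$\tau(E_e)\doteq\prod_{\zeta^m=1}A(\mu)\,D(\zeta t,\mu)=A(\mu)^m\,D_m(t^m,\mu).$$
The map $H_1(E_e)\to H$ is injective. Hence $E_e$ is acyclic over $\matQ(H)$, with torsion $A(\mu^{\varepsilon_e})^mf_e$. By (T2), each piece $S_v\times S^1$ is acyclic, with torsion a power of $\mu-1$. Every cutting torus contains a meridian, which is non-trivial in $H$, so we conclude by (T1).
\end{proof}

By Propositions \ref{prop:criterion} and \ref{prop:torsion}, the manifold $X$ has no spine.

\begin{proof}[Proof of Theorem \ref{thm:spineless}]
The surface group $\Gamma_0<W$ is convex cocompact by Lemma \ref{lem:cocompact}. Any finite-index subgroup $\pi'<\Gamma_0$ contains a finite-index subgroup $\pi$ that is normal in $\Gamma$. The preimage of a spine of $\matH^4/\pi'$ would be a spine of $\matH^4/\pi$, and we have just shown that there is none.
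\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
After a conjugation, we can write the manifold as $M=\matH^4/G$ with $G\cap W$ of finite index in both $G$ and $W$. The surface group $\Gamma_0\cap G$ is convex cocompact, hence quasiconvex in $G$. Suppose that a finite-index subgroup $\pi'$ of it is the fundamental group of a $\pi_1$-injective closed PL surface embedded in a cover of $M$. This surface lifts to an embedded surface in $\matH^4/\pi'$. The inclusion of the lift induces an isomorphism on fundamental groups between aspherical spaces, so the lift is a spine. This contradicts Theorem \ref{thm:spineless}.
\end{proof}

\end{document}
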